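\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amssymb,amsfonts,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mbar}[1]{\overline{\mathcal{M}}_{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\PEff}{\overline{\operatorname{Eff}}}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{Im}

\title{The effective cone of $\Mbar{g,1}$ is not polyhedral}
\author{Claude}
\date{Autonomous unpublished manuscript}

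\begin{document}

\begin{abstract}
We show that for every $g \geq 3$ the pseudoeffective cone of divisors on
$\Mbar{g,1}$ is not polyhedral and the effective cone is not closed. This
settles the question of polyhedrality for all $\Mbar{g,n}$ with $g, n \geq 1$.
Both properties fail at the pullback of the theta divisor along $(2g-2)x - K$,
which we prove to span an extremal ray. The proof combines a nef curve class
built from $\lambda_g$, a transversality statement for the Abel--Jacobi map, and
a count of sections on the compactified Jacobian.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}
A line bundle of degree $g-1$ on a family of curves of genus $g$ singles out the
fibers on which it has a section. These usually form a divisor on the base, the
pullback of the theta divisor. On $\Mbar{g,n}$ this construction produces the
Weierstra\ss{} divisor and many of its relatives, whose classes were computed by
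R.~Hain \cite{hain} and F.~M\"uller \cite{mueller} (see also \cite{gz}). One
reason for computing such classes is to learn about the cone $\Eff(\Mbar{g,n})$
of effective divisors and its closure $\PEff(\Mbar{g,n})$, and the first
question about these cones is whether finitely many classes generate them.

With a single marked point $x$, the line bundles available on a curve $C$ are
$\O_C\big((2k+1)(g-1)x - kK_C\big)$. The corresponding pullbacks of the theta
divisor have class $(k+\frac12)^2\theta + \lambda/2 - \delta_0/8$, where
$\theta$ is the following class.

\begin{definition}
For $1 \leq i \leq g-1$ let $\delta_i$ be the boundary class on $\Mbar{g,1}$ of
curves with a separating node whose \emph{unmarked} side has genus $i$. We put
\begin{equation}
\label{eq:theta}
\theta := 2g(g-1)\psi - 6\lambda + \frac12\delta_0
- \sum_{i=2}^{g-1} 2i(i-1)\delta_i .
\end{equation}
\end{definition}

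Up to a factor, $\theta$ is the N\'eron--Tate height of $(2g-2)x - K_C$. It
appears in the work of A.~Moriwaki \cite{moriwaki} and of Hain \cite{hain}, and
it has non-negative degree on every complete curve meeting the interior of
$\Mbar{g,1}$.

We study the pseudoeffective cone near $\theta$. Let $g \geq 3$. In Theorem
\ref{thm:face} we prove that $\theta$, $\delta_0$ and $\delta_1$ span a face of
$\PEff(\Mbar{g,1})$, and that no effective divisor has class $\theta$. Thus
$\theta$ spans an extremal ray, and \emph{$\Eff(\Mbar{g,1})$ is not closed}. Our
main result, Theorem \ref{thm:main}, concerns the function
\begin{equation}
\label{eq:beta}
\beta(a) := \max\big\{ b \,\big|\, \theta + a\lambda - b\delta_1 \in
\PEff(\Mbar{g,1}) \big\},
\end{equation}
which describes the boundary of a plane section of the cone. It says that there
are constants $c_1, c_2 > 0$, depending on $g$, such that
\begin{equation}
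\label{eq:main}
c_1\, a^{\frac{2g-2}{2g-1}} \;\leq\; \beta(a) \;\leq\; c_2\, a^{\frac12}
\qquad \text{for } 0 \leq a \leq 1.
\end{equation}
No piecewise linear function satisfies these bounds, so
\emph{$\PEff(\Mbar{g,1})$ is not polyhedral}.

Non-polyhedral effective cones were found on $\Mbar{1,n}$ for $n \geq 3$ by
D.~Chen and I.~Coskun \cite{chen-coskun}, and on $\Mbar{g,n}$ for $g \geq 2$ and
$n \geq g+1$ by S.~Mullane \cite{mullane-eff}, in both cases by exhibiting
infinitely many extremal divisors. Mullane \cite{mullane-nonpoly} later covered
all $g \geq 2$ and $n \geq 2$, by showing that the dual cone is not polyhedral
at the class of a fiber of a forgetful map. For genus zero see
\cite{cltu,mullane-iso}. The argument of \cite{mullane-nonpoly} needs a second
marked point, and indeed the cone of $\Mbar{2,1}$ is polyhedral by a result of
W.~Rulla \cite{rulla}. Together with these results, \eqref{eq:main} shows that
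for $g, n \geq 1$ the cone $\PEff(\Mbar{g,n})$ is polyhedral only when $(g,n)$
is $(1,1)$, $(1,2)$ or $(2,1)$. The case of $\Mbar{g}$ remains open, since there
is no analogue of $\theta$ without a marked point. We also do not know the exact
order of $\beta$ at $0$.

For large $g$ even the slope of $\Mbar{g}$ has not been determined exactly (its
order of magnitude was found by B.~Bakker and S.~Grushevsky
\cite{bakker-grushevsky}), so the first difficulty is to locate a useful point
on the boundary of the cone. We do this with the curve class
$\lambda_g\theta^gH^{g-3}$, where $H$ is ample. It vanishes on $\theta$, and the
factor $\lambda_g$ makes it nef by removing the locus where the Abel--Jacobi map
is undefined. The key step is to show that it is positive on every prime divisor
except $\Delta_0$ and $\Delta_1$, and this gives the upper bound in
\eqref{eq:main}. The lower bound comes from the fact that $\Delta_1$ is mapped
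into the theta divisor for \emph{every} $k$, so that vanishing along $\Delta_1$
imposes unusually few conditions on sections.

Several ingredients are adapted from elsewhere. Proving non-polyhedrality by a
tangency is in the spirit of \cite{mullane-nonpoly}. The comparison of
Fubini--Study forms with the Betti form under multiplication maps follows
P.~Habegger \cite{habegger}. Lemma \ref{lem:transversal} is related to the
results of Andr\'e, Corvaja and Zannier \cite{acz} and of Gao \cite{gao} on the
rank of the Betti map, although our proof does not use them. Filtering sections
by their order of vanishing along a boundary divisor is Tai's method, as used in
\cite{bakker-grushevsky}.

In Section \ref{sec:preliminaries} we recall what we need about $\theta$, Hodge
classes and compactified Jacobians. The nef curve class is constructed in Section
\ref{sec:test_class} and intersected with prime divisors in Section
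\ref{sec:intersections}. Section \ref{sec:effective} produces the effective
divisors, and the theorems are proved in Section \ref{sec:cone}.

\subsection*{Notation}
We work over $\C$. Unless stated otherwise, $g \geq 3$, $X := \Mbar{g,1}$ and
$N := \dim X = 3g-2$. The space $N^1(X)$ of real divisor classes has the basis
$\lambda, \psi, \delta_0, \dots, \delta_{g-1}$ (see \cite{ac}), and $\Delta_i$ is
the boundary divisor corresponding to $\delta_i$. Intersection numbers are taken
on the moduli stack, and we often omit pullbacks from the notation.

We write $D \preceq D'$ if $D' - D$ is pseudoeffective. An intersection number
of nef classes does not decrease when a factor $D$ is replaced by a nef class
$D' \succeq D$. The letters $c$ and $C$ in estimates denote positive constants,
which may change from line to line. They may depend on $g$ and on the choices
fixed at the start of a statement, but not on the quantities that vary in it.

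\section{Preliminaries}
\label{sec:preliminaries}

\subsection{The class $\theta$}
Let $\pi\colon \mathcal{C} \to X$ be the universal curve, $\sigma$ its section
and $\omega_\pi$ its dualizing sheaf. Let $B_i \subseteq \mathcal{C}$ be the
divisor swept out by the unmarked sides of genus $i$. Using additive notation,
put
\begin{equation*}
\N := (2g-2)\sigma - \omega_\pi - \sum_{i \geq 1}(2i-1)B_i, \qquad
\L_k := k\N + (g-1)\sigma - \sum_{i \geq 1}(i-1)B_i .
\end{equation*}
On the unmarked side of genus $i$ of a separating node, $\N$ has degree $0$ and
$\L_k$ has degree $i-1$. Throughout the paper $k$ is a positive integer and
$t := k + \frac12$.

\begin{lemma}
\label{lem:classes}
We have $\theta = -\frac12\pi_*(\N^2)$ and
$-c_1(R\pi_*\L_k) = t^2\theta + \lambda/2 - \delta_0/8$.
\end{lemma}
\begin{proof}
The first formula follows from
\begin{gather*}
\pi_*(\omega_\pi^2) = 12\lambda - \sum_{i \geq 0}\delta_i, \qquad
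\pi_*(\omega_\pi\sigma) = -\pi_*(\sigma^2) = \psi, \\
\pi_*(\omega_\pi B_i) = (2i-1)\delta_i, \qquad \pi_*(B_i^2) = -\delta_i,
\end{gather*}
the remaining products having zero pushforward. For the second, note that
$\L_k - \frac12\omega_\pi = t\N + \frac12\sum B_i$ and $\pi_*(\N B_i) = 0$. By
Grothendieck--Riemann--Roch,
\begin{equation*}
-c_1(R\pi_*\L_k) = -\lambda - \frac12\pi_*\big(\L_k(\L_k - \omega_\pi)\big)
= -\lambda + t^2\theta + \frac18\sum_{i\geq1}\delta_i
+ \frac18\pi_*(\omega_\pi^2). \qedhere
\end{equation*}
\end{proof}

Formula \eqref{eq:theta} and the lemma also make sense for $g = 2$. Over the
locus of curves of compact type, $\N$ is a section of the universal Jacobian,
and $\theta$ is the pullback of the symmetric theta class $T$ trivialized along
the zero section \cite{hain,gz}. On an abelian scheme of relative dimension $h$
one has $T^{h+1} = 0$ with rational coefficients \cite{deninger-murre}.

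\subsection{Hodge classes}
Let $\E$ be the Hodge bundle and $\lambda_j := c_j(\E)$, so that
$\lambda = \lambda_1$. We recall the following facts, mostly from
\cite{mumford-enum}.

The class $\lambda_g$ vanishes on every cycle lying over $\Delta_0$. Hence two
classes that agree on curves of compact type have the same product with
$\lambda_g$. Next, $c(\E)c(\E^\vee) = 1$. Therefore $\lambda_g$ is the
pushforward of $\zeta^{2g-1}$, where $\zeta$ is the tautological class on the
bundle $\P(\E)$ of one-dimensional quotients. The class $\zeta$ is nef
\cite{fujita}. The cotangent classes on $\Mbar{g,n}$ are nef and big
\cite{keel}, and $\lambda$ is nef, and big on $\Mbar{g}$.

Consider a gluing map $\prod_v \Mbar{g_v,n_v} \to X$ whose graph is a tree. The
class $\lambda_g$ pulls back to $\prod_v\lambda_{g_v}$. On curves of compact type
$\theta$ pulls back to a sum $\sum_v\theta_v$, where $\theta_v$ is the pullback
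of $T$ along the restriction of $\N$ to the component $v$. By the above,
\begin{equation}
\label{eq:vanishing}
\lambda_g\theta^{g+1} = 0 \qquad \text{and} \qquad
\lambda_{g_v}\theta_v^{g_v+1} = 0 .
\end{equation}

We shall use the following Hodge integrals \cite{faber,faber-pandharipande}:
\begin{equation}
\label{eq:hodge}
\begin{aligned}
\Mbar{1,1}\colon\quad & \lambda_1 = \tfrac{1}{24}; \\
\Mbar{2,1}\colon\quad & \lambda_2\psi^2 = \tfrac{7}{5760}, \quad
\lambda_1\lambda_2\psi = \tfrac{1}{2880}; \\
\Mbar{3,1}\colon\quad & \lambda_1\lambda_3\psi^3 = \tfrac{41}{1451520}, \quad
\lambda_2\lambda_3\psi^2 = \tfrac{1}{120960}, \quad
\lambda_1\lambda_2\lambda_3\psi = \tfrac{1}{362880}.
\end{aligned}
\end{equation}
Since $\lambda_1^2 = 2\lambda_2$ and $\lambda_2^2 = 0$ in genus two, we get on
$\Mbar{2,1}$
\begin{equation}
\label{eq:genus2}
\lambda_2\theta^2 = \lambda_2(4\psi - 6\lambda)^2 = \tfrac{1}{360}.
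\end{equation}

\subsection{The compactified Jacobian}
\label{ssec:jacobian}
We fix a finite surjective morphism $S \to X$ from a smooth connected projective
variety \cite{kresch-vistoli}. A class on $X$ is pseudoeffective if and only if
its pullback to $S$ is. Let $S^\circ \subseteq S$ be the open set of curves on
which every node joining two different components is separating. It contains the
curves of compact type, and its complement has codimension at least two.

A torsion-free sheaf of rank one with $\chi = 0$ on a nodal curve is
\emph{semistable} if all its subsheaves have $\chi \leq 0$. By V.~Alexeev
\cite{alexeev}, such sheaves on the fibers of the family over $S$ have a
projective moduli space $P \to S$ with fibers of dimension $g$. The sheaves with
$h^0 > 0$ form a relatively ample Cartier divisor $\Theta \subseteq P$, whose
fibers over $S$ have dimension $g-1$. The pullback of $\O(\Theta)$ along the map
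defined by a family of sheaves is the inverse of its determinant of cohomology.

On a curve in $S^\circ$, orient each separating node towards the marked side. The
degree of $\L_k$ on a component is then its arithmetic genus minus one plus the
number of separating nodes pointing at it, so $\L_k$ is semistable
\cite{alexeev}. We obtain sections $s_k\colon S^\circ \to P$.

Fix an ample class $A$ on $X$ such that $A$ and $A + \delta_1$ are very ample
line bundles on $S$ and $\Theta + A$ is ample on $P$. Put $F := \Theta + 2A$. By
Lemma \ref{lem:classes},
\begin{equation}
\label{eq:sF}
s_k^*F = t^2\theta + B, \qquad \text{where } B := 2A + \lambda/2 - \delta_0/8 .
\end{equation}
If $Z \subseteq S$ is a subvariety not lying over $\Delta_0$, we denote by $Z_k$
a resolution of singularities of the closure of $s_k(Z \cap S^\circ)$ in $P$. It
is birational to $Z$, and $F$ is semiample on it. In particular we have a
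birational morphism $\mu\colon S_k \to S$ with $\mu_*F = t^2\theta + B$. Letting
$k$ tend to infinity, we see that $\theta$ is pseudoeffective.

\section{Construction of the test class}
\label{sec:test_class}
After multiplication by $\lambda_g$, the class $\theta$ behaves like a nef class.

\begin{lemma}
\label{lem:positivity}
Let $Z$ be a subvariety of $S$ or of $X$ of dimension $g + j + r$, and let $\Pi$
be a product of $r$ nef classes. Then $\lambda_g\theta^j\Pi \cdot Z \geq 0$.
\end{lemma}
\begin{proof}
It suffices to treat $Z \subseteq S$. If $Z$ lies over $\Delta_0$, the number is
zero. Otherwise $F$ and $t^2\theta + B$ agree on $Z_k$ away from $\Delta_0$, so
\begin{equation}
\label{eq:limit}
\lambda_gF^j\Pi \cdot Z_k = \lambda_g(t^2\theta + B)^j\Pi \cdot Z
= t^{2j}\,\lambda_g\theta^j\Pi \cdot Z + O(t^{2j-2}).
\end{equation}
The left hand side equals the product $\zeta^{2g-1}F^j\Pi$ of nef classes on
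$\P(\E)\times_S Z_k$, which is non-negative.
\end{proof}

\begin{lemma}
\label{lem:subvariety}
Let $Z \subseteq W$ be subvarieties of $X$ of dimensions $g+j$ and $g+j+r$, and
let $H$ be ample. If $\lambda_g\theta^j \cdot Z > 0$, then
$\lambda_g\theta^jH^r \cdot W > 0$.
\end{lemma}
\begin{proof}
We may assume that $H$ is rational. Cutting $W$ with $r$ general hypersurfaces
of large degree through $Z$, we represent a multiple of $H^r \cdot W$ by an
effective cycle containing $Z$. Now apply Lemma \ref{lem:positivity}.
\end{proof}

For an ample rational class $H$ on $X$ we define a symmetric bilinear form on
$N^1(X)$ by
\begin{equation*}
Q(D,D') = Q_H(D,D') := \lambda_g\,\theta^{g-1}H^{g-3} \cdot D \cdot D' .
\end{equation*}
The same formula, divided by the degree of $S \to X$, extends $Q$ to $N^1(S)$.
By Lemma \ref{lem:positivity}, both $Q(\,\cdot\,,\theta)$ and $Q(\,\cdot\,,H)$
are non-negative on pseudoeffective classes. The former is the intersection with
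the test class $\lambda_g\theta^gH^{g-3}$ of the introduction. We have
$Q(\delta_0,\,\cdot\,) = 0$, and $Q(\theta,\theta) = 0$ by \eqref{eq:vanishing}.

For $h = 1, 2$ let $\Gamma_h \subseteq X$ be the boundary stratum of chains of
$g-h$ elliptic curves followed by a tail of genus $h$, with the marked point on
the first elliptic curve. It is the image of
$(\Mbar{1,2})^{g-h}\times\Mbar{h,1}$.

\begin{lemma}
\label{lem:chains}
We have $\lambda_g\theta^{g-1}\cdot\Gamma_1 > 0$ and
$\lambda_g\theta^g\cdot\Gamma_2 > 0$. In particular $Q(\theta,H) > 0$.
\end{lemma}
\begin{proof}
Consider one of the first $g-h$ components, with special points $y$ and $y'$,
such that the part of the chain beyond $y'$ has genus $i$. The restriction of
$\N$ to it is $\O(2i(y-y'))$. For a fixed elliptic curve and moving $y$ the class
$\theta_v$ has degree $(2i)^2$, so $\lambda_1\theta_v = i^2/6$ on $\Mbar{1,2}$.
On a tail of genus one $\N$ is trivial, and on a tail of genus two it is
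$\O(2y - K)$. By \eqref{eq:vanishing} and \eqref{eq:genus2}, the two numbers are
\begin{equation*}
\frac{(g-1)!}{24}\prod_{i=1}^{g-1}\frac{i^2}{6} \qquad \text{and} \qquad
\frac{g!}{720}\prod_{i=2}^{g-1}\frac{i^2}{6}.
\end{equation*}
The last assertion follows from Lemma \ref{lem:subvariety} with $W = X$.
\end{proof}

\begin{proposition}
\label{prop:index}
The form $Q$ is negative semidefinite on the hyperplane
$\theta^\perp := \{ R \in N^1(S) \mid Q(R,\theta) = 0 \}$.
\end{proposition}
\begin{proof}
By the Hodge index theorem on $\P(\E)\times_S S_k$, the form
$\zeta^{2g-1}F^{g-1}H^{g-3}DD'$ has at most one positive eigenvalue. As in
\eqref{eq:limit}, $Q$ is a limit of positive multiples of these forms, so it has
the same property. If $R \in \theta^\perp$ had $Q(R,R) > 0$, then $Q$ would be
negative semidefinite on $R^\perp$, and the isotropic vector $\theta \in R^\perp$
would lie in the radical of $Q$. This contradicts $Q(\theta,H) > 0$.
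\end{proof}

\section{Intersections with prime divisors}
\label{sec:intersections}
We now show that the test class vanishes on no prime divisor other than
$\Delta_0$ and $\Delta_1$. From this we derive an inequality for arbitrary
effective divisors.

\subsection{Boundary divisors}

\begin{lemma}
\label{lem:boundary}
We have $Q(\delta_i,\theta) > 0$ for $i \geq 2$, whereas
\begin{equation*}
Q(\delta_1,\theta) = 0 \qquad \text{and} \qquad Q(\delta_1,\delta_1) < 0 .
\end{equation*}
\end{lemma}
\begin{proof}
For $i \geq 2$ the divisor $\Delta_i$ contains $\Gamma_2$, so Lemmas
\ref{lem:subvariety} and \ref{lem:chains} apply.

The divisor $\Delta_1$ is the image of $M := \Mbar{1,1}\times\Mbar{g-1,2}$. As
$\N$ is trivial on the elliptic tail, $\theta$ comes from the factor of genus
$g-1$, and $Q(\delta_1,\theta) = 0$ by \eqref{eq:vanishing}. The curve class
$\gamma := \lambda_g\theta^{g-1}H^{g-3}$ on $M$ is non-negative on effective
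divisors, and $\gamma\cdot H > 0$ because $\Gamma_1 \subseteq \Delta_1$. Hence
$\gamma$ is positive on big classes. The pullback of $\delta_1$ to $M$ is
$\Delta' - \psi' - \psi''$, where $\psi'$ and $\psi''$ are the cotangent classes
at the node and $\Delta'$ is the divisor of curves with a second unmarked
elliptic tail. On $\Delta'$ the class $\theta$ comes from a factor of genus
$g-2$, so $\gamma\cdot\Delta' = 0$. Therefore
\begin{equation}
\label{eq:Q11}
Q(\delta_1,\delta_1) = -\gamma\cdot(\psi' + \psi''),
\end{equation}
which is negative since $\psi' + \psi''$ is big on $M$.
\end{proof}

\subsection{Divisors meeting the interior}
Here we work locally on the Teichm\"uller space of one-pointed curves. Let
$\omega_1,\dots,\omega_g$ be the normalized basis of $V := H^0(C,K_C)$, which we
use to identify $V$ with $\C^g$. Let $\tau$ be the period matrix, and let $z$ be
a local holomorphic lift to $\C^g$ of the class of $(2g-2)x - K_C$ in the
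Jacobian. The real vector
\begin{equation*}
b := (\im\tau)^{-1}\im z
\end{equation*}
is characterized by the condition that $z - \tau b$ is real.

The cotangent space at $(C,x)$ is $H^0(C,2K_C + x)$. By Rauch's formula we may
normalize this identification so that $d\tau_{jl} = \omega_j\omega_l$. Define a
linear map
\begin{equation*}
\nabla\colon V \to H^0(C,2K_C + x), \qquad \omega_j \mapsto dz_j .
\end{equation*}
For $\eta, \omega \in V = \C^g$, the components of $dz - d\tau\,\eta$ span the
image $(\nabla - \eta)V$ of the map $\omega' \mapsto \nabla\omega' -
\eta\omega'$, and the components of $d\tau\,\omega$ span $\omega V$.

\begin{lemma}
\label{lem:nabla}
Let $\omega \in V$ be non-zero.
\begin{enumerate}
\item The differential $\nabla\omega$ has a pole at $x$ if and only if
$\omega(x) \neq 0$.
\item If $p \neq x$ is a zero of $\omega$, then
$\ord_p\nabla\omega < \ord_p\omega$.
\item If $(2g-2)x \not\sim K_C$, then $\nabla - \eta$ is injective for every
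$\eta \in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\omega = \sum u_j\omega_j$ and $f := \sum u_jz_j$, so that
$\nabla\omega = df$. Moving $x$ on the fixed curve $C$ gives a tangent vector
that pairs with a cotangent vector by taking its residue at $x$. The derivative
of $f$ in this direction is $(2g-2)\omega(x)$, which proves (1).

For (2), let $m := \ord_p\omega$ and choose a coordinate $w$ at $p$ with
$\omega = d(w^{m+1})$. Deform $C$ by cutting out a small disc around $p$ and
gluing in a disc with coordinate $w'$, where $w^{m+1} = w'^{\,m+1} + \epsilon$.
The form $\omega$ extends over the new disc with a zero of order $m$ at $w' = 0$.
Its periods, and hence the $u_j$, are unchanged, and so are its other zeros. Up
to a period of $\omega$ we have
$f = \sum_{p'}\ord_{p'}(\omega)\int_{p'}^x\omega$, so $f$ changes by
$-m\epsilon$. The Kodaira--Spencer class of this deformation is represented by a
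multiple of the vector field $w^{-m}\partial_w$ on a circle around $p$. It pairs
to zero with every quadratic differential vanishing to order $m$ at $p$. Hence
$\nabla\omega$ does not vanish to that order.

Finally, if $\nabla\omega = \eta\omega$, then by (2) the form $\omega$ has no
zero other than $x$.
\end{proof}

\begin{lemma}
\label{lem:transversal}
Let $E$ be a locally closed complex submanifold of codimension one in
Teichm\"uller space. Then there are a point $e \in E$ and a vector
$\omega \in \C^g$ such that the $2g$ components of $dz - d\tau\,b$ and
$d\tau\,\omega$ are linearly independent on $T_eE$.
\end{lemma}
\begin{proof}
The locus where $(2g-2)x \sim K_C$ has codimension $g-1 \geq 2$, and the
hyperelliptic locus has codimension $g-2$. After shrinking $E$ we may therefore
assume that it misses the former, and that either it misses the latter, or
$g = 3$ and it is open in the latter. For $e = (C,x) \in E$ let
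$q \in H^0(2K_C+x)$ span the conormal line of $E$, and put
\begin{equation*}
Z_e := \big\{ \eta \in V \,\big|\,
\dim\big((\nabla-\eta)V + \omega V + \C q\big) \leq 2g
\text{ for all } \omega \in V \big\}.
\end{equation*}
This set is defined by equations that are polynomial in $\eta$ and holomorphic
in $e$. Suppose that the lemma is false. Then $b(e) \in Z_e$ for all $e \in E$.

We first show that $\dim Z_e \geq 2$. For $e'$ near $e$ put
\begin{equation*}
b(e,e') := \big(\tau(e) - \overline{\tau(e')}\big)^{-1}
\big(z(e) - \overline{z(e')}\big).
\end{equation*}
This is holomorphic in $e$ and antiholomorphic in $e'$, and $b(e,e) = b(e)$. A
function with these two properties that vanishes on the diagonal vanishes near
it. Applying this to the equations of $Z_e$ gives $b(e,e') \in Z_e$. For fixed
$e$, the differential of $e' \mapsto b(e,e')$ at $e$ is
$-(2i\im\tau)^{-1}\overline{(dz - d\tau\,b)}$. By Lemma \ref{lem:nabla}(3) the
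components of $dz - d\tau\,b$ are independent, so on the hyperplane $T_eE$ this
differential has rank at least $g-1 \geq 2$.

From now on fix $e$. The closure of $Z_e$ in the projective completion of $V$
has infinitely many points $[\eta]$ at infinity. For such a point there are
$\eta_j \in Z_e$ and $\epsilon_j \to 0$ with $\epsilon_j\eta_j \to \eta$. The
space $(\nabla-\eta_j)V + \omega V + \C q$ contains $\nabla\omega$ and
$(\epsilon_j\nabla - \epsilon_j\eta_j)V$. By semicontinuity of the rank,
\begin{equation*}
\dim\big(\eta V + \omega V + \C\nabla\omega + \C q\big) \leq 2g
\qquad \text{for all } \omega \in V.
\end{equation*}
The intersection $\eta V \cap \omega V$ is isomorphic to $H^0(C,\O_C(G))$, where
$G$ is the divisor of common zeros of $\eta$ and $\omega$. If $\deg G \leq 1$,
then $\eta V + \omega V$ has dimension $2g-1$. If moreover $\omega(x) \neq 0$,
then $\nabla\omega$ has a pole and is not in this space. We conclude that
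\begin{equation}
\label{eq:q}
q \in \eta V + \omega V + \C\nabla\omega \qquad \text{whenever }
\deg G \leq 1 \text{ and } \omega(x) \neq 0.
\end{equation}

In the hyperelliptic case, $q$ is holomorphic and anti-invariant under the
hyperelliptic involution. For general $\omega$, \eqref{eq:q} then gives
$q \in \eta V + \omega V$. This is impossible, as this space consists of
invariant differentials.

Now let $C$ be non-hyperelliptic. Since there are infinitely many $[\eta]$, their
zeros form an infinite subset of $C$. As $h^0(K_C - x) \geq 2$, we can choose
$\eta$ and a zero $p \neq x$ of $\eta$ such that $q(p) \neq 0$ and such that some
$\omega_0 \in H^0(K_C - x)$ has a simple zero at $p$. The system $|K_C - p|$ is
base point free, so a general $\omega \in H^0(K_C - p)$ has $G = p$ and
$\omega(x) \neq 0$. All elements of $\eta V + \omega V$ vanish at $p$ and are
holomorphic at $x$. So \eqref{eq:q} shows, in fixed local coordinates, that
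$(\res_x q,\, q(p))$ is a non-zero multiple of
$(\res_x\nabla\omega,\, \nabla\omega(p))$. Hence $\res_x q \neq 0$ and
\begin{equation*}
\res_x(q)\cdot\nabla\omega(p) = q(p)\cdot\res_x(\nabla\omega).
\end{equation*}
This equation is linear in $\omega \in H^0(K_C-p)$, so it also holds for
$\omega_0$. But by Lemma \ref{lem:nabla} we have $\res_x(\nabla\omega_0) = 0$ and
$\nabla\omega_0(p) \neq 0$, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:null}
If $E \subseteq S$ is a prime divisor lying over neither $\Delta_0$ nor
$\Delta_1$, then $Q(E,\theta) > 0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:boundary} we may assume that the open subset
$E^\circ \subseteq E$ of smooth curves is not empty. For a vector $\xi$ of
$(1,0)$-forms let
\begin{equation*}
\rho(\xi) := i\sum_{j,l}\big((\im\tau)^{-1}\big)_{jl}\,
\xi_j\wedge\overline{\xi_l},
\end{equation*}
which is a semipositive $(1,1)$-form.

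Let $\Lambda$ be the $g$-th Segre form of the Hodge metric, that is, the part of
degree $(g,g)$ of the inverse of the total Chern form of $\E^\vee$. The curvature
of $\E$, evaluated on a vector of the fiber, is a positive multiple of
$\rho(d\tau\,\omega)$, where $\omega \in \C^g$ corresponds to that vector under a
real-linear isomorphism. Hence at each point $\Lambda$ is a positive multiple of
the average of $\rho(d\tau\,\omega)^g$ over a sphere in $\C^g$. Polynomials in
the Chern forms of the Hodge metric represent, as currents, the corresponding
polynomials in the Chern classes of the extended bundle $\E$ (see
\cite{mumford-prop} and \cite[Section 5]{kollar}). Thus $\Lambda$ represents
$\lambda_g$. If $\alpha_F$ and $\alpha_H$ are Fubini--Study forms on $P$ and $S$
representing $F$ and $H$, then
\begin{equation}
\label{eq:integral}
\lambda_gF^gH^{g-3}\cdot E_k = \int_{E^\circ}
\Lambda\wedge(s_k^*\alpha_F)^g\wedge\alpha_H^{g-3}.
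\end{equation}
The integrand is an average of products of semipositive forms. So it is
non-negative, and it can only decrease when $s_k^*\alpha_F$ is replaced by a
smaller semipositive form.

Choose a small relatively compact open set $U$ around a general point of
$E^\circ$, which embeds into Teichm\"uller space. Over a neighborhood of its
closure, a theta characteristic identifies $P$ with the family of tori
$\C^g/(\mathbb{Z}^g + \tau\mathbb{Z}^g)$. This family carries the Betti form
$\rho\big(dZ - d\tau\,(\im\tau)^{-1}\im Z\big)$, where $Z$ is the coordinate on
$\C^g$. By compactness, $\alpha_F$ dominates a positive multiple of it over $U$.
The section $s_k$ is given by $Z = tz$ plus a half-period, so
\begin{equation*}
s_k^*\alpha_F \geq c\,t^2\rho(dz - d\tau\,b) \qquad \text{on } U,
\end{equation*}
with $c$ independent of $k$. By Lemma \ref{lem:transversal}, the form
$\Lambda\wedge\rho(dz - d\tau\,b)^g\wedge\alpha_H^{g-3}$ is strictly positive at
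some point of $U$. Hence \eqref{eq:integral} is at least $c\,t^{2g}$, and the
claim follows from \eqref{eq:limit}.
\end{proof}

\subsection{An inequality for effective divisors}
Let $\mathcal{K} \subseteq N^1(X)$ be the closed convex cone spanned by the prime
divisors other than $\Delta_0$ and $\Delta_1$. Since $\PEff(X)$ contains no line,
a sum of closed convex subcones of it is closed, and so
\begin{equation}
\label{eq:decomposition}
\PEff(X) = \mathcal{K} + \R_{\geq0}\,\delta_0 + \R_{\geq0}\,\delta_1 .
\end{equation}

\begin{proposition}
\label{prop:inequality}
For every $R \in \theta^\perp$ there is a constant $C$ such that
\begin{equation}
\label{eq:inequality}
Q(D,R)^2 \leq C\, Q(D,\theta)\,Q(D,H) \qquad \text{for all } D \in \mathcal{K}.
\end{equation}
\end{proposition}
\begin{proof}
Together with $Q(D,\theta) \geq 0$ and $Q(D,H) \geq 0$, inequality
\eqref{eq:inequality} defines a closed convex cone in $N^1(S)$. So it suffices to
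prove it, with a uniform constant, for the prime divisors $E \subseteq S$ of
Proposition \ref{prop:null}. Put
\begin{equation*}
u := Q(E,\theta)/Q(H,\theta).
\end{equation*}
This is positive. It is rational with bounded denominator, because $E$ is a
Cartier divisor. Hence $u \geq c$. Also $u \leq C\,Q(E,H)$, because
$CH - \theta$ is ample for large $C$.

Choose $m$ such that $T_S(mH)$ is a globally generated vector bundle. The
differential of the equation of $E$ is a non-zero section of
$\Omega_S(E)|_E$, and contracting with a general section of $T_S(mH)$ gives a
non-zero section of $\O_E(E + mH)$. By Lemma \ref{lem:positivity} we get
$Q(E,E) \geq -m\,Q(E,H)$. The class $E' := E - uH$ lies in $\theta^\perp$, and as
$Q(H,H) \geq 0$ it satisfies
\begin{equation*}
-Q(E',E') \leq (m + 2u)\,Q(E,H) \leq C\,u\,Q(E,H).
\end{equation*}
By Proposition \ref{prop:index} the Cauchy--Schwarz inequality holds on
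$\theta^\perp$. Therefore
\begin{equation*}
|Q(E,R)| \leq \sqrt{Q(E',E')\,Q(R,R)} + u\,|Q(H,R)|
\leq C\sqrt{u\,Q(E,H)}. \qedhere
\end{equation*}
\end{proof}

\section{Construction of effective divisors}
\label{sec:effective}
In this section we count sections of $F$ on $S_k$ that vanish along the preimage
of $\Delta_1$. The first two lemmas explain why this preimage has small degree.

\begin{lemma}
\label{lem:in_theta}
The map $S_k \to P$ sends every point lying over $\Delta_1$ into $\Theta$.
\end{lemma}
\begin{proof}
Choose a map from the spectrum of a discrete valuation ring to $S_k$ that sends
the closed point to the given point and the generic point to a smooth curve.
After a finite extension of the ring, the restriction of $\L_k$ to the generic
fiber extends to a flat family of sheaves $\I$ whose special fiber $\I_0$ is
semistable \cite{esteves}. Then $\I_0$ represents the image of our point in $P$.

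Let $C_1$ be an unmarked elliptic tail of the special fiber, possibly nodal,
attached at the point $p$. Removing the other components of the special fiber
from the total space leaves a normal surface whose special fiber
$C_1\setminus\{p\}$ is a principal prime divisor. On this surface $\I$ and
$\omega_\pi^{-k}\big((2k+1)(g-1)\sigma\big)$ are reflexive sheaves of rank one
that agree on the generic fiber, so they are isomorphic. Hence $\I_0$ is trivial
on $C_1\setminus\{p\}$.

It follows that the restriction of $\I_0$ to $C_1$ modulo torsion is
$\O_{C_1}(dp)$ for some $d$. The largest subsheaf of $\I_0$ supported on $C_1$ is
$\O_{C_1}((d-1)p)$ or $\O_{C_1}(dp)$, according as $\I_0$ is locally free at $p$
or not. By semistability the quotient has $\chi \geq 0$ and the subsheaf has
$\chi \leq 0$. So $\O_{C_1}$ is either a quotient or a subsheaf of $\I_0$. In
both cases $h^0(\I_0) = h^1(\I_0) > 0$.
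\end{proof}

\begin{lemma}
\label{lem:degree_theta}
There is a constant $C$ such that for every subvariety $W \subseteq \Theta$ of
dimension $d \geq g-1$ and every $v \geq 1$ we have
\begin{equation*}
(F + vA)^d\cdot W \leq C\sum_{i=0}^{g-1} v^{d-i}\,F^iA^{d-i}\cdot W .
\end{equation*}
\end{lemma}
\begin{proof}
Let $rF$ be very ample and let $s \in S$. The fiber of $\Theta$ over $s$ has
dimension $g-1$, so there are $g$ sections of $rF$ without a common zero on it.
Let $\mathfrak{b} \subseteq \O_\Theta$ be their base ideal. The image in $S$ of
its zero locus is closed and misses $s$. Hence for some $l$ there is a section
$f$ of $lA$ on $S$ that does not vanish at $s$ and whose pullback to $\Theta$
lies in $\mathfrak{b}\cdot\O(lA)$. By quasi-compactness, finitely many such
sections $f$ have no common zero on $S$.

Given $W$, choose one of them that does not vanish identically on $W$, and pass
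to a resolution of the blowup of $W$ along the corresponding ideal
$\mathfrak{b}$. There we have $rF = G + G'$, where $G$ is the pullback of the
hyperplane class under a morphism to $\P^{g-1}$, and both $G'$ and $lA - G'$ are
effective. Thus $G \preceq rF \preceq G + lA$ and $G^g = 0$, which gives
\begin{equation*}
(F+vA)^d \leq \big(G/r + (v + l/r)A\big)^d
\leq C\sum_{i=0}^{g-1}v^{d-i}G^iA^{d-i}
\leq C\sum_{i=0}^{g-1}v^{d-i}F^iA^{d-i}. \qedhere
\end{equation*}
\end{proof}

\begin{lemma}
\label{lem:degrees}
On $S_k$ we have $F^iA^{N-i} \leq C\,t^{2i}$ for all $i$, and
$F^N \geq c\,t^{2g}$ for large $k$.
\end{lemma}
\begin{proof}
A general member of $|rF|$ on $S_k$ contains no exceptional divisor of $\mu$, so
it is contained in the pullback of its image. Hence
$F \preceq \mu^*(t^2\theta + B) \preceq Ct^2A$, and the first bound follows.

Since $F - A$ is nef, we have $F^N \geq F^gA^{2g-2}$. There is a constant $C$
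such that $\lambda_g\cdot Z \leq CA^g\cdot Z$ for every effective $g$-cycle $Z$
on $S$, as one sees by comparing a smooth form representing $\lambda_g$ with a
power of a K\"ahler form. Applying this to $Z = \mu_*(F^gA^{g-2})$ and using
\eqref{eq:limit}, we obtain
\begin{equation*}
C\,F^N \geq \lambda_gF^gA^{g-2}
= t^{2g}\lambda_g\theta^gA^{g-2}\cdot S + O(t^{2g-2}).
\end{equation*}
The leading coefficient is positive by Lemma \ref{lem:chains}.
\end{proof}

\begin{proposition}
\label{prop:effective}
There is a constant $c > 0$ such that the class
\begin{equation*}
t^2\theta + B - c\,t^{\frac{2}{2g-1}}\,\delta_1
\end{equation*}
is pseudoeffective for all large $k$.
\end{proposition}
\begin{proof}
Let $D$ be the pullback of the divisor $\Delta_1$ to $S_k$, and let $v$ be an
integer with $1 \leq v \leq t^2$. Filtering sections by their order of vanishing
along $D$ gives
\begin{equation*}
h^0\big(S_k,\, m(F - vD)\big) \geq h^0(S_k,\, mF)
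- \sum_{j=0}^{mv-1}h^0(D,\, mF - jD).
\end{equation*}
Both $A + D$ and $A$ are globally generated, so multiplication by general
sections embeds each space in the sum into $H^0(D,\, m(F + vA))$. By the
asymptotic Riemann--Roch theorem for nef classes \cite[Section 1.4]{lazarsfeld},
$F - vD$ is therefore big as soon as
\begin{equation}
\label{eq:criterion}
F^N > N\,v\,(F + vA)^{N-1}\cdot D .
\end{equation}

By Lemma \ref{lem:in_theta}, every component of $D$ maps into $\Theta$. We apply
Lemma \ref{lem:degree_theta} to their images; components with an image of smaller
dimension contribute nothing. Using $D \preceq CA$, Lemma \ref{lem:degrees} and
$v \leq t^2$, we get
\begin{equation*}
(F+vA)^{N-1}\cdot D \leq C\sum_{i=0}^{g-1}v^{N-1-i}F^iA^{N-i}
\leq C\sum_{i=0}^{g-1}v^{N-1-i}t^{2i} \leq C\,v^{2g-2}t^{2g-2}.
\end{equation*}
As $F^N \geq c\,t^{2g}$, inequality \eqref{eq:criterion} holds whenever
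$v^{2g-1} \leq c\,t^2$ for a suitable constant $c$. Take the largest such $v$ and
push $F - vD$ forward to $S$.
\end{proof}

\section{The cone near $\theta$}
\label{sec:cone}
To identify the face containing $\theta$ we need to know the classes that are
invisible to all the forms $Q_H$. We compute these in genus three and then use
induction. Only the description of the face depends on this computation; Theorem
\ref{thm:main} does not.

\subsection{The case $g = 3$}
Here $Q(D,D') = \lambda_3\theta^2DD'$ does not involve $H$.

\begin{lemma}
\label{lem:genus3}
For $g = 3$, the radical of $Q$ on $N^1(X)$ is spanned by $\delta_0$.
\end{lemma}
\begin{proof}
We claim that the matrix of $Q$ on the classes
$\theta, \lambda, \delta_1, \delta_2$ is
\begin{equation*}
\renewcommand{\arraystretch}{1.3}
\begin{pmatrix}
0 & \frac{11}{3780} & 0 & \frac{1}{180} \\
\frac{11}{3780} & \frac{1}{630} & \frac{1}{540} & \frac{1}{540} \\
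0 & \frac{1}{540} & -\frac{13}{1728} & \frac{3}{320} \\
\frac{1}{180} & \frac{1}{540} & \frac{3}{320} & -\frac{11}{2880}
\end{pmatrix}.
\end{equation*}
All computations are made after multiplication by $\lambda_3$, using
\eqref{eq:hodge}. Put $\theta_0 := 12\psi - 6\lambda$, so that
$\theta = \theta_0 - 4\delta_2$.

On $\Delta_2 = \Mbar{1,2}\times\Mbar{2,1}$ we mark classes from the two factors
by one and two primes. Every class from the first factor may be replaced by a
multiple of $\psi'$, where $\lambda_1\psi' = \frac1{24}$. With
$\theta'' = 4\psi'' - 6\lambda''$, the restrictions are
\begin{gather*}
\theta = 16\psi' + \theta'', \qquad \theta_0 = 12\psi' - 6\lambda'', \qquad
\lambda = \lambda'', \\
\delta_1 = \psi' + \delta_1'', \qquad \delta_2 = -\psi' - \psi''.
\end{gather*}
On $\Mbar{2,1}$, the degrees of $\lambda_2\theta''$ on
$\theta'', \lambda'', \delta_1'', \psi''$ are
$\frac1{360}, \frac1{720}, \frac1{144}, \frac1{360}$. A class $D$ restricting to
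$u\psi' + D''$ has
$Q(\delta_2,D) = \frac1{24}\big(\frac{u}{360} + 32\lambda_2\theta''D''\big)$, and
this gives the last row.

Next, $\theta^2 = \theta_0^2 - 4\delta_2(\theta + \theta_0)$ and
$\theta^3 = \theta_0^3 - 4\delta_2(\theta^2 + \theta\theta_0 + \theta_0^2)$.
Evaluating the terms with $\delta_2$ by the restrictions above, we find
\begin{equation*}
Q(\lambda,\theta) = \tfrac{11}{840} - \tfrac{11}{1080}, \qquad
Q(\lambda,\lambda) = \tfrac{1}{630} - 0, \qquad
Q(\lambda,\delta_1) = \tfrac{1}{480} - \tfrac{1}{4320},
\end{equation*}
where in each case the first term is the contribution of the power of
$\theta_0$. Finally, by \eqref{eq:Q11} we have
$Q(\delta_1,\delta_1) = -\frac1{24}\lambda_2\theta^2\psi_y$, computed on
$\Mbar{2,2}$, where $y$ is the point at which the tail is attached. The dilaton
equation gives $\lambda_2\theta_0^2\psi_y = \frac38$. The only component of
$\delta_2$ on which $\psi_y$ is non-zero is $\Mbar{1,2}\times\Mbar{1,2}$, with $x$
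and $y$ on different sides, and it contributes $-4\cdot\frac{16+12}{24^2}$. So
$\lambda_2\theta^2\psi_y = \frac{13}{72}$, which proves the claim.

In the span of the four classes, the orthogonal complement of $\theta$ is spanned
by $\theta$, $\delta_1$ and $R := 21\lambda - 11\delta_2$. We have
$Q(R,R) = -\frac{593}{960}$ and $Q(R,\delta_1) = -\frac{37}{576}$, so the
determinant of $Q$ on $R$ and $\delta_1$ is $\frac{1}{1920} \neq 0$. As $\theta$
is not in the radical, the matrix is invertible.
\end{proof}

\subsection{The general case}

\begin{lemma}
\label{lem:radical}
Suppose that $R \in N^1(X)$ satisfies
$\lambda_g\theta^{g-1}R\,D_1\cdots D_{g-2} = 0$ for all
$D_1,\dots,D_{g-2} \in N^1(X)$. Then $R$ is a multiple of $\delta_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:genus3} we may assume $g \geq 4$ and use induction. Write the
restriction of a class $D$ to $\Delta_{g-1} = \Mbar{1,2}\times\Mbar{g-1,1}$ as
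$D' + D''$. The map $D \mapsto D''$ sends $\psi$ to $0$ and $\delta_{g-1}$ to
$-\psi$, and it sends the other basis elements to the classes of the same name.
So it is surjective with kernel $\R\psi$, and $\theta''$ is the class
\eqref{eq:theta} in genus $g-1$. By adding a multiple of $\psi$, we can lift any
class on $\Mbar{g-1,1}$ to a class $D$ with $\lambda_1D' = 0$.

Take $D_1 = \delta_{g-1}$ and let the other $D_j$ be such lifts. With
$\Pi := D_2''\cdots D_{g-2}''$ the hypothesis becomes
\begin{equation*}
\lambda_{g-1}(\theta'')^{g-2}
\Big((\lambda_1R')\,\theta'' + (g-1)(\lambda_1\theta')\,R''\Big)\,\Pi = 0 .
\end{equation*}
Here $\lambda_1\theta' = (g-1)^2/6$ is not zero. By induction $R''$ is a
combination of $\theta''$ and $\delta_0$, so $R = u\theta + v\psi + w\delta_0$.
The hypothesis also gives $Q(R,\theta) = Q(R,H) = 0$. Now $Q(\theta,H) > 0$, and
hence $Q(\theta,\psi) > 0$ because $\psi$ is big. It follows first that $v = 0$
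and then that $u = 0$.
\end{proof}

\begin{theorem}
\label{thm:face}
Let $g \geq 3$ and let $H$ be an ample rational class. The face of
$\PEff(\Mbar{g,1})$ on which the nef curve class $\lambda_g\theta^gH^{g-3}$
vanishes is
\begin{equation*}
\R_{\geq0}\,\theta + \R_{\geq0}\,\delta_0 + \R_{\geq0}\,\delta_1 .
\end{equation*}
In particular $\theta$ spans an extremal ray. This ray contains no non-zero
effective class, so $\Eff(\Mbar{g,1})$ is not closed.
\end{theorem}
\begin{proof}
We know that $\theta$, $\delta_0$ and $\delta_1$ lie in the face. By
\eqref{eq:decomposition} it remains to consider $D \in \mathcal{K}$ with
$Q_H(D,\theta) = 0$. For two ample classes, a large multiple of one minus the
other is ample, so by Lemma \ref{lem:positivity} this equation holds for every
$H$. By Proposition \ref{prop:inequality}, the linear form $Q_H(D,\,\cdot\,)$
vanishes on the kernel of $Q_H(\theta,\,\cdot\,)$. Consider the polynomials
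\begin{equation*}
f_1(H) := \lambda_g\theta^{g-1}DH^{g-2}, \qquad
f_2(H) := \lambda_g\theta^gH^{g-2}
\end{equation*}
on $N^1(X)$. Their differentials at $H$ are $g-2$ times these two linear forms,
so they are proportional at every ample rational $H$. By Euler's identity the
factor is $f_1/f_2$. Thus $d(f_1/f_2) = 0$, and $f_1 = uf_2$ for a constant $u$.
Polarizing this identity and applying Lemma \ref{lem:radical} to $D - u\theta$,
we get $D = u\theta + w\delta_0$.

Intersecting with a general fiber of $X \to \Mbar{g}$ shows that $u \geq 0$. The
curves obtained by attaching a pencil of plane cubics to a fixed two-pointed
curve of genus $g-1$ sweep out $\Delta_1$, so they have non-negative degree on
$\mathcal{K}$. Their degrees on $\lambda, \delta_0, \delta_1$ are $1, 12, -1$,
and the other basic classes have degree zero. So they have degree $0$ on $\theta$
and degree $12w$ on $D$, whence $w \geq 0$.

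If $\theta$ were the class of an effective real divisor, then by Proposition
\ref{prop:null} this divisor would be supported on $\Delta_0\cup\Delta_1$. This
contradicts \eqref{eq:theta}.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $g \geq 3$. There are constants $c_1, c_2 > 0$ such that the function $\beta$
of \eqref{eq:beta} satisfies
\begin{equation*}
c_1\,a^{\frac{2g-2}{2g-1}} \leq \beta(a) \leq c_2\,a^{\frac12}
\qquad \text{for } 0 \leq a \leq 1 .
\end{equation*}
In particular $\PEff(\Mbar{g,1})$ is not polyhedral.
\end{theorem}
\begin{proof}
Since $\theta$ and $\lambda$ are pseudoeffective, $\beta$ is non-negative and
non-decreasing.

For the upper bound, \eqref{eq:decomposition} gives a class
$D = \theta + a\lambda - b\delta_1 - w\delta_0$ in $\mathcal{K}$ with
$b \geq \beta(a)$. By Lemmas \ref{lem:positivity} and \ref{lem:boundary},
\begin{gather*}
Q(D,\theta) = a\,Q(\lambda,\theta), \qquad Q(D,H) \leq Q(\theta+\lambda,H), \\
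Q(D,\delta_1) = a\,Q(\lambda,\delta_1) - b\,Q(\delta_1,\delta_1)
\geq b\,|Q(\delta_1,\delta_1)| .
\end{gather*}
As $Q(\delta_1,\delta_1) \neq 0$, Proposition \ref{prop:inequality} with
$R = \delta_1$ gives $b^2 \leq Ca$.

For the lower bound, note that $\theta$ has positive degree on the general fiber
of $X \to \Mbar{g}$ and that $\lambda$ is big on $\Mbar{g}$. So
$\theta + m\lambda$ is big for large $m$, and as $\theta$ is pseudoeffective,
$\theta + \lambda$ is big too. Choose $m$ with $B \preceq m(\theta+\lambda)$. By
Proposition \ref{prop:effective}, the class
\begin{equation*}
(t^2 + m)\,\theta + m\lambda - c\,t^{\frac{2}{2g-1}}\delta_1
\end{equation*}
is pseudoeffective for large $k$. With $a_k := m/(t^2+m)$ this gives
$\beta(a_k) \geq c\,a_k^{(2g-2)/(2g-1)}$. Since $a_k \to 0$ and
$a_{k+1}/a_k \to 1$, monotonicity extends the bound to all $a \in [0,1]$, with a
smaller constant.

If the cone were polyhedral, $\beta$ would be piecewise linear. But
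$\beta(0) = 0$, while $\beta(a)/a$ is unbounded as $a \to 0$.
\end{proof}

\begin{corollary}
Let $g \geq 1$ and $n \geq 1$. The cone $\PEff(\Mbar{g,n})$ is polyhedral if and
only if $(g,n)$ is $(1,1)$, $(1,2)$ or $(2,1)$. For $g \geq 3$ the cone
$\Eff(\Mbar{g,n})$ is not closed.
\end{corollary}
\begin{proof}
The spaces $\Mbar{1,1}$ and $\Mbar{1,2}$ have Picard number at most two, and the
cone of $\Mbar{2,1}$ is polyhedral by \cite{rulla}. The cone is not polyhedral
for $g = 1$ and $n \geq 3$ by \cite{chen-coskun}, nor for $g \geq 2$ and
$n \geq 2$ by \cite{mullane-nonpoly}. Theorem \ref{thm:main} covers the remaining
cases.

For $g \geq 3$ the pullback of $\theta$ to $\Mbar{g,n}$ is pseudoeffective. If it
were effective, we could intersect it with $n-1$ general very ample divisors and
push forward to $\Mbar{g,1}$. A positive multiple of $\theta$ would then be
effective, contrary to Theorem \ref{thm:face}.
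\end{proof}

\begin{thebibliography}{CLTU23}

\bibitem[AC87]{ac} E.~Arbarello and M.~Cornalba, \emph{The Picard groups of the
moduli spaces of curves}, Topology \textbf{26} (1987).

\bibitem[ACZ20]{acz} Y.~Andr\'e, P.~Corvaja and U.~Zannier, \emph{The Betti map
associated to a section of an abelian scheme}, Invent. Math. \textbf{222} (2020).

\bibitem[Ale04]{alexeev} V.~Alexeev, \emph{Compactified Jacobians and Torelli
map}, Publ. RIMS \textbf{40} (2004).

\bibitem[BG26]{bakker-grushevsky} B.~Bakker and S.~Grushevsky, \emph{The
asymptotic slopes of $\overline{\mathcal{M}}_g$ and $\overline{\mathcal{A}}_g$},
arXiv:2612.02343.

\bibitem[CC14]{chen-coskun} D.~Chen and I.~Coskun, \emph{Extremal effective
divisors on $\overline{\mathcal{M}}_{1,n}$}, Math. Ann. \textbf{359} (2014).

\bibitem[CLTU23]{cltu} A.-M.~Castravet, A.~Laface, J.~Tevelev and L.~Ugaglia,
\emph{Blown-up toric surfaces with non-polyhedral effective cone}, J. Reine
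Angew. Math. \textbf{800} (2023).

\bibitem[DM91]{deninger-murre} C.~Deninger and J.~Murre, \emph{Motivic
decomposition of abelian schemes and the Fourier transform}, J. Reine Angew.
Math. \textbf{422} (1991).

\bibitem[Est01]{esteves} E.~Esteves, \emph{Compactifying the relative Jacobian
over families of reduced curves}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem[Fab99]{faber} C.~Faber, \emph{Algorithms for computing intersection
numbers on moduli spaces of curves, with an application to the class of the locus
of Jacobians}, New trends in algebraic geometry, Cambridge Univ. Press, 1999.

\bibitem[FP00]{faber-pandharipande} C.~Faber and R.~Pandharipande, \emph{Hodge
integrals and Gromov--Witten theory}, Invent. Math. \textbf{139} (2000).

\bibitem[Fuj78]{fujita} T.~Fujita, \emph{On K\"ahler fiber spaces over curves},
J. Math. Soc. Japan \textbf{30} (1978).

\bibitem[Gao20]{gao} Z.~Gao, \emph{Generic rank of Betti map and unlikely
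intersections}, Compos. Math. \textbf{156} (2020).

\bibitem[GZ14]{gz} S.~Grushevsky and D.~Zakharov, \emph{The double ramification
cycle and the theta divisor}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[Hab13]{habegger} P.~Habegger, \emph{Special points on fibered powers of
elliptic surfaces}, J. Reine Angew. Math. \textbf{685} (2013).

\bibitem[Hai13]{hain} R.~Hain, \emph{Normal functions and the geometry of moduli
spaces of curves}, Handbook of moduli, Vol.~I, International Press, 2013.

\bibitem[Kee99]{keel} S.~Keel, \emph{Basepoint freeness for nef and big line
bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

\bibitem[Kol87]{kollar} J.~Koll\'ar, \emph{Subadditivity of the Kodaira
dimension: fibers of general type}, Algebraic geometry, Sendai 1985, Adv. Stud.
Pure Math. \textbf{10}, 1987.

\bibitem[KV04]{kresch-vistoli} A.~Kresch and A.~Vistoli, \emph{On coverings of
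Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math.
Soc. \textbf{36} (2004).

\bibitem[Laz04]{lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry
I}, Springer, 2004.

\bibitem[Mor02]{moriwaki} A.~Moriwaki, \emph{Nef divisors in codimension one on
the moduli space of stable curves}, Compos. Math. \textbf{132} (2002).

\bibitem[Mul17]{mullane-eff} S.~Mullane, \emph{On the effective cone of
$\overline{\mathcal{M}}_{g,n}$}, Adv. Math. \textbf{320} (2017).

\bibitem[Mul21]{mullane-nonpoly} S.~Mullane, \emph{Non-polyhedral effective cones
from the moduli space of pointed curves}, Trans. Amer. Math. Soc. \textbf{374}
(2021); arXiv:2001.08204.

\bibitem[Mul25]{mullane-iso} S.~Mullane, \emph{Isoresidual fibrations and the
birational geometry of moduli of pointed stable curves}, arXiv:2510.25044.

\bibitem[M\"ul13]{mueller} F.~M\"uller, \emph{The pullback of a theta divisor to
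$\overline{\mathcal{M}}_{g,n}$}, Math. Nachr. \textbf{286} (2013).

\bibitem[Mum77]{mumford-prop} D.~Mumford, \emph{Hirzebruch's proportionality
theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem[Mum83]{mumford-enum} D.~Mumford, \emph{Towards an enumerative geometry
of the moduli space of curves}, Arithmetic and geometry, Vol.~II, Birkh\"auser,
1983.

\bibitem[Rul06]{rulla} W.~Rulla, \emph{Effective cones of quotients of moduli
spaces of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc.
\textbf{358} (2006).

\end{thebibliography}
\end{document}
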